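\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}

\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{\z@}%
 {-2.5ex plus -1ex minus -.2ex}{-1ex}{\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{subsubsection}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}

\newcommand{\ms}[1]{\mathscr{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Aa}{\mathbb{A}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\can}{\mathrm{can}}
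\newcommand{\oE}{\overline{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Product formula for $p$-adic epsilon factors\\ in any dimension over a perfect field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a proper scheme over a perfect field of characteristic $p$. We factor the determinant of the cohomology of a holonomic arithmetic $F$-$\ms{D}$-module on $X$ into local epsilon factors indexed by closed points. The formula is exact, with no restriction on $p$, on the dimension or singularities of $X$, or on the ramification. The factor at $x$ depends only on the $p$-adic differential equations obtained by restricting the module to arcs through $x$. For curves over finite fields we recover the theorem of Abe and Marmora. The main tool is a locality theorem for direct images in the Grothendieck group, which we deduce from semistable reduction and the minimal slope theorem.
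\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

For an $\ell$-adic sheaf on a curve over a finite field, the constant of the functional equation is a product of local constants. This was conjectured by Deligne and proved by Laumon \cite{Lau}. Abe and Marmora \cite[Theorem 7.2.5]{AM} obtained the same factorization for holonomic arithmetic $\ms{D}$-modules with Frobenius structure. Their theorem is one of the inputs of the Langlands correspondence for isocrystals \cite{Ab1}.

In this article we remove its two geometric hypotheses. The ground field may be any perfect field, and the curve may be replaced by any proper scheme.

We need some notation. Let $k$ be a perfect field of characteristic $p$, and let $\Pic(k)$ be the group of isomorphism classes of $F$-isocrystals of rank one over $k$. For a bounded holonomic $F$-complex $\ms{M}$ on a proper $k$-scheme $X$, the \emph{global} epsilon factor is
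\[
 \varepsilon(X,\ms{M}):=\det R\Gamma(X,\ms{M})^{-1}\in\Pic(k).
\]
If $k$ is finite, this is the constant of the functional equation, up to the sign $(-1)^{\chi(X,\ms{M})}$. If $k$ is algebraically closed, it records the alternating sum of the Frobenius slopes of the cohomology.

On a curve, the local factors depend on a differential form. In general we fix a \emph{frame} $\bt$ of $X$ (Definition \ref{frame}). A finite morphism $X\to(\PP)^n$ is an example. Frames exist on every proper scheme, and no transversality with respect to $\ms{M}$ is required. We define \emph{local} epsilon factors $\varepsilon_x(\ms{M},\bt)\in\Pic(k)$, almost all trivial, and prove (Theorem \ref{main}) that
\begin{equation}\tag{PF}
 \varepsilon(X,\ms{M})=\prod_{x\in|X|}\varepsilon_x(\ms{M},\bt).
\end{equation}
The factors are local in the following sense. Each germ of a curve through $x$, defined over a perfect extension of $k$, gives by restriction of $\ms{M}$ a virtual differential module with Frobenius structure over a Robba ring. \emph{These virtual modules determine $\varepsilon_x(\ms{M},\bt)$.} When $k$ is finite, curves over finite fields suffice.

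For a smooth curve over any perfect field we then attach local factors to every meromorphic form $\omega\neq0$. The formula takes the shape it has in \cite{AM}, to which it reduces for finite $k$ (Theorem \ref{curves}). In any dimension we obtain twist formulas (Corollaries \ref{twist} and \ref{chern}). For instance, let $Y$ be smooth and projective of dimension $n$, let $V$ be the complement of a strict normal crossing divisor $D$, and let $E$ be an overconvergent $F$-isocrystal on $V$ with unipotent monodromy along $D$. Then
\[
 \det R\Gamma_{\mathrm{rig},c}(V,E)\cong\det R\Gamma_{\mathrm{rig},c}(V)^{\otimes\rk E}\otimes(\det E)\bigl(c_n(T_Y(-\log D))\bigr).
\]

The closest earlier results are $\ell$-adic. Yasuda \cite{Ya} and Guignard \cite{Gu1} proved the product formula for curves over perfect fields, and Guignard \cite{Gu2} extended it to proper schemes. Takeuchi \cite{Ta} gave a microlocal formula modulo roots of unity. Over finite fields, twist formulas are due to S.~Saito \cite{Sa} for smooth sheaves and to Umezaki, Yang and Zhao \cite{UYZ} in general. Two of our constructions come from Guignard. One is the definition of local factors through the cohomology of Katz--Gabber extensions. The other is to keep this cohomology, rather than its determinant, so that the construction can be iterated. The determinant argument on $\PP$ is Laumon's.

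The new difficulty for $p$-adic coefficients is locality. The $\ell$-adic factors depend on the restriction of the sheaf to the henselization at $x$. For isocrystals such a statement says little, since they are not locally constant: two convergent $F$-isocrystals with the same fiber at $x$ need not be isomorphic on any \'etale neighborhood of $x$. On curves, Abe and Marmora deal with this by analytifying microdifferential operators. We work instead in the Grothendieck group, in three steps.
\begin{enumerate}
 \item A class is determined by its values at points with values in perfect fields. This replaces the Chebotarev theorem. It follows from the minimal slope theorem of Tsuzuki \cite{Ts} and D'Addezio \cite{DA}.
 \item Call a class \emph{virtually smooth} if it is constant along every arc. Multiplication by such a class commutes with direct images under open immersions.
 \item By Kedlaya's semistable reduction theorem, every class is built from virtually smooth classes whose values are restrictions of the given class to arcs.
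\end{enumerate}
The use of equivariant alterations here is modeled on Gabber's proof of independence of $\ell$ \cite{Fu} and on its later forms \cite{Vi,LZ}.

Our formulas are equalities of isomorphism classes. In dimension $>1$ we do not claim that the local factors depend only on the differentials of the frame. We also do not compare the zero-cycle in the general twist formula with Berthelot's characteristic cycle.

\bigskip
The article has four sections. In \S1 we define the values of a class at points and along arcs, and we prove (1). In \S2 we compute the direct image of a unipotent isocrystal and deduce (2) and (3). In \S3 we prove the product formula on $\PP$, with arbitrary ramification at infinity. In \S4 we define the local factors, state and prove the main results, and give the twist formulas.

\subsection*{Conventions and Notation}

\subsubsection{}\label{coeff}
Throughout, $k$ is a perfect field of characteristic $p>0$. We fix a finite extension $\Lambda$ of $\mathbb{Q}_p$ containing a root $\pi$ of $X^{p-1}+p$, whose residue field $\FF$, with $p^h$ elements, is a subfield of $k$. Over a perfect extension $\kappa$ of $k$, the coefficients lie in $\Lambda\otimes_{W(\FF)}W(\kappa)$, and $F$ is the $h$-th Frobenius. The word \emph{isocrystal}, used alone, means overconvergent $F$-isocrystal. We write $\ms{L}$ for the dual of Dwork's isocrystal $\ms{L}_\pi$ on $\Aa$, and $\ms{L}(f)$ for its pull-back by a function $f$.

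Let $K_0(\kappa)$ be the Grothendieck ring of $F$-isocrystals over $\kappa$. Let $\LL$ be the class of the Tate object on which Frobenius acts by $p^h$; it has slope $1$. The ring $K_0(\kappa)$ is graded by slopes, so $1-\LL$ is not a zero divisor. We have maps $\rk\colon K_0(\kappa)\to\mathbb{Z}$ and $\det\colon K_0(\kappa)\to\Pic(\kappa)$. We write $a\equiv b$ if $a$ and $b$ have the same rank and the same determinant.

For a closed point $x$ of a $k$-scheme, let $r_x\colon\Spec k_x\to\Spec k$ be the structural morphism, $N_x\colon\Pic(k_x)\to\Pic(k)$ the norm, and $\delta_x:=\det r_{x*}\one$. Then $\delta_x^2=1$, and
\begin{equation}\label{detrules}
 \det r_{x*}a=\delta_x^{\rk a}\,N_x(\det a),\qquad \det(ab)=(\det a)^{\rk b}(\det b)^{\rk a}.
\end{equation}

\subsubsection{}\label{six}
A \emph{space} is either a separated $k$-scheme of finite type, or a quotient stack $[Y/G]$ with $Y$ quasi-projective and $G$ a finite group. We use the six functors on bounded holonomic $F$-complexes of \cite[\S\S1.1, 1.4, 2.3]{Ab1}, written as in the $\ell$-adic theory. In particular we use duality, proper and smooth base change, the projection and K\"unneth formulas, and invariance under representable universal homeomorphisms. Isocrystals are shifted and twisted so that the trivial one is the unit object $\one$. Tensoring with an isocrystal on a smooth space commutes with direct images from open subspaces.

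Let $K_0(X)$ be the Grothendieck ring of this category. Every class is a virtual isocrystal on each stratum of some stratification by smooth spaces. A class vanishes if its restrictions to the strata do. For $S\subset X$ locally closed, $\one_S$ denotes the extension by zero of $\one$. For $a\in K_0(X)$ we put
\[
 \varepsilon(X,a):=\det R\Gamma_c(X,a)^{-1},\qquad \chi(X,a):=\rk R\Gamma_c(X,a).
\]

\subsubsection{}\label{rankone}
On a smooth connected scheme, unit-root convergent $F$-isocrystals are the same as continuous $\Lambda$-representations of the fundamental group \cite{Cr}. An object of rank one is a constant twist of a unit-root one. Hence an isocrystal of rank one on a curve extends across every point where its differential module is constant. Likewise, an isocrystal of rank one on $\Aa$ which is regular at infinity is constant, since its character is tame.

\section{Grothendieck groups and arcs}

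In this section we regard classes in $K_0(X)$ as functions, first on points and then on arcs.

\subsection{Values at points}

\subsubsection{}\label{points}
A \emph{point} of a space $X$ is an element $y\in X(\kappa)$, where $\kappa$ is a perfect extension of $k$. Given $a\in K_0(X)$, choose a smooth stratum containing $y$ on which $a$ is a virtual isocrystal, and pull it back to $\kappa$. This gives the \emph{value} $a(y)\in K_0(\kappa)$. The map $a\mapsto a(y)$ is a ring homomorphism, compatible with pull-backs.

Suppose $X=[Y/G]$. Let $W$ be the open subset of a faithful linear representation of $G$ on which the action is free. Then $\widetilde X:=(Y\times W)/G$ is a scheme, smooth over $X$, and \emph{the pull-back $K_0(X)\to K_0(\widetilde X)$ is injective}. Indeed, let $Z\subset Y$ be a smooth $G$-stable stratum. The pull-back of isocrystals from $Z$ to $Z\times\mathbb{A}^N$ is fully faithful, with image stable under subobjects. The same holds for restriction to the dense open subset $Z\times W$ \cite[\S\S5.2, 5.3]{Ke1}. So distinct simple equivariant isocrystals remain simple and distinct.

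\begin{prop}\label{inj}
A class in $K_0(X)$ which vanishes at every point is zero. If $k$ is finite, points over finite fields suffice. In particular, $1-\LL$ is not a zero divisor in $K_0(X)$.
\end{prop}

\begin{proof}
By \ref{points} and stratification, we may assume that $X$ is a smooth connected scheme and that the class is $a=\sum n_i[E_i]$, with the $E_i$ simple and pairwise non-isomorphic and all $n_i\neq0$. The assertion for finite $k$ is then the Chebotarev theorem for isocrystals \cite[Appendix]{Ab1}.

In general, shrink $X$ so that the convergent $F$-isocrystals underlying the $E_i$ have slope filtrations. Write $S_1$ for the first step, which has minimal slope. We use the following theorem \cite[Theorem 1.2.2]{DA}: if $N$ is a convergent subobject of an isocrystal with constant slopes, and $\overline N$ is the smallest overconvergent subobject containing $N$, then $S_1N=S_1\overline N$. It applies with our coefficients, because $\overline N$ is stable under $\Lambda$ when $N$ is.

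If $0\neq N\subset S_1E_i$, then $\overline N=E_i$, so $N=S_1E_i$. Thus $S_1E_i$ is simple. Suppose $S_1E_i\cong S_1E_j$ with $i\ne j$, and let $N\subset E_i\oplus E_j$ be the graph of an isomorphism. Then $\overline N=E_i\oplus E_j$, whose first step is larger than $N$. This is a contradiction, so the $S_1E_i$ are pairwise non-isomorphic.

Let $\zeta$ be the perfection of the generic point. Its Galois group surjects onto $\pi_1(X)$. So restriction to $\zeta$ is fully faithful on unit-root objects and induces a bijection on their subobjects. The same follows for isoclinic objects of slope $\mu$, by the Morita equivalence given by a constant object of slope $-\mu$. Take for $\mu$ the least slope of all the $E_i$. The part of slope $\mu$ of $a(\zeta)$ is $\sum n_i[(S_1E_i)_\zeta]$, summed over the $E_i$ having this slope. It is not zero.
\end{proof}

\subsection{Differential modules and arcs}

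\subsubsection{}\label{local}
Let $\mc{K}=\kappa(\!(u)\!)$ and $\eta=\Spec\mc{K}$. A \emph{module on $\eta$} is a free differential module with Frobenius structure over the Robba ring of $\mc{K}$. Their Grothendieck ring $K_0(\eta)$ contains $K_0(\kappa)$ as the subring of \emph{constant} classes.

Let $L/\mc{K}$ be a finite Galois extension with group $G$, inertia group $I_L$ and residue field $l$. An $F$-isocrystal $V_0$ over $l$ with a semilinear action of $G$ descends to a module $V$ on $\eta$. We call such modules \emph{split by $L$}. By the $p$-adic local monodromy theorem, every simple module is split by some $L$; see \cite[\S2.1]{AM}.

The theorem of Katz and Gabber \cite[1.4.1]{Ka} extends every finite \'etale $\eta$-scheme, functorially, to a finite \'etale cover of $\Gm=\Spec\kappa[u^{\pm1}]$ which is tame at infinity. Let $C_L$ be the $G$-cover attached to $L$. It maps equivariantly to $\Spec l$. Descending the constant isocrystal $V_0$ along $C_L\to\Gm$ gives the \emph{canonical extension} $V^{\can}$. We also put $\Psi(V):=[V_0^G]\in K_0(\kappa)$. Neither depends on $L$, and we extend both additively from simple modules to $K_0(\eta)$. The map $\Psi$ is $K_0(\kappa)$-linear.

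\begin{lem}\label{pairing}
Let $V\in K_0(\eta)$.

{\normalfont(i)} If $j$ and $i$ are the inclusions of the generic and closed points of the trait, then $i^*j_*V=(1-\LL)\Psi(V)$.

{\normalfont(ii)} If $\Psi(VW)=0$ for every simple module $W$, then $V=0$.
\end{lem}

\begin{proof}
For a module split by $L$, the kernel and cokernel of the connection are $V_0^G$ and $V_0^G(-1)$. They are the cohomology of $i^*j_*V$, cf.\ \cite[3.1.10]{AM}. This gives (i). In a Tannakian category of characteristic zero, the tensor product of two simple objects is semisimple. So for $V$ and $W$ simple, the multiplicity of $\one$ in $\Psi(V\otimes W^\vee)$ is $\dim_\Lambda\mathrm{Hom}(W,V)$. This gives (ii).
\end{proof}

\subsubsection{}\label{arcs}
An \emph{arc} in a space $X$ is a $k$-morphism $\gamma\colon C\to X$ together with a point $c\in C(\kappa)$, where $C$ is a smooth curve over a perfect extension $\kappa$ of $k$. Its \emph{center} is $\gamma(c)\in X(\kappa)$. Constant arcs are allowed. Let $a\in K_0(X)$, and choose a stratification on whose strata $a$ is a virtual isocrystal. A punctured neighborhood of $c$ maps into one stratum. Pulling back and taking the differential module at $c$, we obtain a class
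\[
 a|_\gamma\in K_0(\eta_c).
\]
The map $a\mapsto a|_\gamma$ is a ring homomorphism.

If $X$ is smooth and $V\subset X$ is open and dense, then every $y\in X(\kappa)$ is the center of an arc over $\kappa$ with generic point in $V$. For a scheme, use \'etale coordinates and lift a suitable polynomial curve in affine space. For $X=[Y/G]$, the point $y$ lifts to a rational point of a twisted form of $Y\otimes\kappa$, which is \'etale over $X\otimes\kappa$.

\begin{dfn}\label{null}
(i) A class $a\in K_0(X)$ is \emph{null along} a closed subspace $T$ if $a|_\gamma=0$ for every arc centered in $T$.

(ii) A class $e\in K_0(X)$ is \emph{virtually smooth} if $e|_\gamma$ is the constant class $e(\gamma(c))$ for every arc $\gamma$.
\end{dfn}

Both notions are stable under pull-back, and the classes null along $T$ form an ideal. On a smooth curve, $a$ is null at a closed point $x$ if and only if its \emph{germ}
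\[
 a|_{S_x}:=(a(x),\,a|_{\eta_x})\in K_0(k_x)\times K_0(\eta_x)
\]
is zero. The class of a convergent $F$-isocrystal on a proper scheme is virtually smooth, by Dwork's trick.

\section{Locality of direct images}

We show here that restrictions to arcs control direct images under open immersions. The only computation with $\ms{D}$-modules in the article is in the proof of Proposition \ref{core}.

\subsection{Unipotent isocrystals}

\subsubsection{}\label{natural}
Let $Y$ be smooth and projective, with an action of a finite group $G$. Let $D$ be a $G$-strict normal crossing divisor: it is a $G$-stable strict normal crossing divisor, and distinct components in one orbit are disjoint. Put $\mc{Y}=[Y/G]$. Let $D^{(r)}\subset\mc{Y}$ be the locus lying on exactly $r$ branches of $D$, and let $J\colon V=D^{(0)}\hookrightarrow\mc{Y}$.

An isocrystal $E$ on $V$ is called \emph{unipotent} if it has unipotent monodromy along $D$. It then extends functorially to a locally free convergent logarithmic $F$-isocrystal $\oE$ with nilpotent residues \cite[Theorem 6.4.5]{Ke1}.

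Let $y$ be a point of $D^{(r)}$ over $\kappa$. Lift it to a twisted form of $Y\otimes\kappa$, and choose lifted coordinates $z_1,\dots,z_n$ at $y$ such that $D$ is $z_1\cdots z_r=0$. On the open polydisk $]y[$ we have
\begin{equation}\label{polydisk}
 \oE\cong\Bigl(\oE_y\otimes\mc{O},\ d+\sum_{i\le r}N_i\,\frac{dz_i}{z_i}\Bigr),
\end{equation}
where $\oE_y$ is the fiber at the origin and the residues $N_i$ are commuting and nilpotent \cite[\S\S3.3, 3.6]{Ke1}. Taking horizontal sections repeatedly gives a canonical filtration of $\oE$ on $]y[$ whose graded pieces are constant $F$-isocrystals. The sum of their classes is $[\oE_y]\in K_0(\kappa)$, which is therefore independent of the choices. Pulling back the filtration, we get
\begin{equation}\label{arcvalue}
 E|_\gamma=[\oE_y]\quad\text{for every arc $\gamma$ with center $y$ and generic point in $V$.}
\end{equation}

Now let $D_I$ be an intersection of components of $D$. Filter $\oE|_{D_I}$ by the common kernels of the monomials of a given degree in the residues $N_i$, $i\in I$. These residues vanish on the graded pieces. So the graded pieces do not depend on local liftings or equations, and they are logarithmic $F$-isocrystals with nilpotent residues on $D_I$, for the divisor cut out by the other components (cf.\ \cite[\S3.2]{Ke1}, \cite[\S3]{AC1}). As $D_I$ is proper, they are overconvergent on its open stratum. The construction is canonical, hence equivariant. It gives a class on each $D^{(r)}$, and so a class
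\[
 E^\natural\in K_0(\mc{Y}),\qquad\text{with}\quad J^*E^\natural=[E]\quad\text{and}\quad E^\natural(y)=[\oE_y].
\]
Applying \eqref{arcvalue} on each $D_I$ shows that \emph{$E^\natural$ is virtually smooth}. We extend the notation additively to virtual unipotent isocrystals.

\begin{prop}\label{core}
For a unipotent isocrystal $E$ on $V$, we have in $K_0(\mc{Y})$
\[
 J_*E=\sum_{r\ge0}(1-\LL)^r\,E^\natural\cdot\one_{D^{(r)}}.
\]
\end{prop}

\begin{proof}
By \ref{points}, smooth base change and Proposition \ref{inj}, it suffices to compare the values at a point $y$ of the scheme $\widetilde{\mc{Y}}$. Duality and extraordinary pull-backs commute with extension of the ground field \cite{Be}, as does $J_*E=\oE({}^\dagger D)$. So we may assume that $y$ is rational. We work on an affine formal lifting of a neighborhood of $y$, with coordinates as in \ref{natural} and the Frobenius lifting $z_i\mapsto z_i^{p^h}$. Let $K$ be the coefficient field, $\ms{D}$ the sheaf $\ms{D}^\dagger_{\mathbb{Q}}$, and $\Delta=\ms{D}/\sum z_i\ms{D}$.

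Regard $J_!E$ as a $\ms{D}$-module, and put $T_i(E):=\mathrm{Tor}_i^{\ms{D}}(\Delta,J_!E)$. These $F$-isocrystals over $k$ are the cohomology groups of $i_y^!J_!E$, normalized so that $T_0(E)=E_y$ when $r=0$. Put $\tau(E)=\sum(-1)^i[T_i(E)]$. By duality, $(J_*E)(y)$ is the dual of $\tau(E^\vee)$. So we must show that
\begin{equation}\label{tau}
 \tau(E)=(1-\LL^{-1})^r\,[\oE_y].
\end{equation}

We first disregard Frobenius. Since the residues are nilpotent, the theorem of Caro and Tsuzuki \cite[2.2.9]{CT} says that $\oE({}^\dagger D)$ is induced from the logarithmic $\ms{D}$-module $\oE(D)$. Dually (cf.\ \cite[\S3.4]{AC1}), $J_!E$ is resolved by the logarithmic Spencer complex $\ms{D}\otimes\bigwedge^\bullet\mc{T}(-\log D)\otimes\oE$. The module $\Delta$ is the continuous dual of the ring of functions on $]y[$. Hence $T_\bullet(E)$ is computed by the continuous dual of the logarithmic de Rham complex of $\oE^\vee$ on $]y[$.

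Using \eqref{polydisk}, decompose this de Rham complex by the multidegree $m\in\mathbb{N}^n$, and put $N_i=0$ for $i>r$. Contraction with $z_i\partial_i$ is a homotopy between $0$ and $m_i-N_i^\vee$. For $m_i\neq0$ this operator is invertible, and the norm of its inverse grows at most polynomially in $m_i$. So the part $m\neq0$ is continuously contractible. Therefore, functorially in $E$,
\begin{equation}\label{koszul}
 T_i(E)\cong H_i\bigl(\text{Koszul complex of $N_1,\dots,N_r$ on $\oE_y$}\bigr).
\end{equation}

For $i=0$ this isomorphism respects Frobenius. Indeed, it is induced by the map $\iota\colon\oE\to J_!E$, $v\mapsto1\otimes v$. By the Spencer presentation, horizontal $\mc{O}$-linear maps $\oE\to J_!E$ correspond to endomorphisms of $J_!E$, and these are determined by their restrictions outside $D$. So $\iota$ is the only such map which is the identity outside $D$, and it commutes with Frobenius.

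To dispose of the other $T_i$ we use logarithm sheaves, as in Beilinson's construction of nearby cycles. Let
\[
 P_m=\mc{O}\otimes K[x_1,\dots,x_r]/(x_1^m,\dots,x_r^m),\qquad\nabla=d+\sum x_i\frac{dz_i}{z_i},
\]
with Frobenius multiplying a monomial of degree $d$ by $p^{-hd}$. It is an iterated extension of constant objects, of total class $(1+\LL^{-1}+\dots+\LL^{1-m})^r$. By \eqref{koszul},
\[
 T_i(E\otimes P_m)=\mathrm{Tor}_i^{K[x]}\bigl(K[x]/(x_1^m,\dots,x_r^m),\,\oE_y\bigr),
\]
where $x_j$ acts on $\oE_y$ by $-N_j$. Choose $c$ such that all $N_j^c=0$, and let $m\ge 2c$. Then $T_0(E\otimes P_m)\cong\oE_y$, compatibly with Frobenius.

For $i>0$, compute Tor with the Koszul complex of $x_1^m,\dots,x_r^m$. The map $T_i(E\otimes P_m)\to T_i(E\otimes P_{m-c})$ is given by products of $i$ of the $x_j^c$, so it is zero. Hence $T_i(E\otimes P_m)$ is a quotient of $T_i(E\otimes Q)$, where $Q=\ker(P_m\to P_{m-c})$. The constituents of $Q$ are $\LL^{-d}$ with $d\geq m-c$. So the slopes of $T_i(E\otimes P_m)$ are at most $B-m$, for a constant $B$ independent of $m$.

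Thus $\tau(E)(1+\dots+\LL^{1-m})^r$ and $[\oE_y]$ agree in slopes $>B-m$. Multiplying by $(1-\LL^{-1})^r$ and letting $m\to\infty$, we obtain \eqref{tau}.
\end{proof}

\subsection{Virtually smooth classes and direct images}

\begin{lem}\label{alter}
Let $X$ be a proper space and $S\subset X$ a smooth connected locally closed subspace. Let finitely many isocrystals on $S$ be given. There exist $(\mc{Y},V)$ as in {\normalfont\ref{natural}} and a morphism $f\colon\mc{Y}\to X$ with image $\overline S$ such that $f(V)\subset S$, the given isocrystals become unipotent on $V$, and $f$ is a representable universal homeomorphism over a dense open subspace of $S$.
\end{lem}

\begin{proof}
Suppose $X$ is a scheme. By Kedlaya's theorem \cite[2.4.4]{Ke4}, there is an alteration of $\overline S$ with normal crossing boundary on which the isocrystals are unipotent. Pass to a normal closure of its function field and apply de Jong's equivariant theorem \cite[5.13]{dJ}. We get a dominating alteration $Y$ as in \ref{natural}, with $G$ acting faithfully and $k(Y)^G$ purely inseparable over $k(S)$. Unipotence is preserved by pull-back.

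If $X=[X'/H]$, replace $X'$ by a component of the preimage of $\overline S$, and $H$ by its stabilizer. Let $\overline H$ be the image of $H$ in $\mathrm{Aut}(X')$. Construct as above an alteration $(Y,G_1)$ of the scheme $X'/H$ which dominates a semistable alteration of $X'$. Then take $G=G_1\times_{\overline H}H$.
\end{proof}

\begin{prop}\label{structure}
Let $X$ be a proper space. Every $a\in K_0(X)$ is a finite sum
\[
 a=\sum_i f_{i*}(e_i\cdot\one_{V_i}),
\]
where $f_i\colon\mc{Y}_i\to X$ is a morphism from a smooth proper space, $V_i\subset\mc{Y}_i$ is open and dense, and $e_i$ is virtually smooth. If $a$ is null along $T$, then $e_i$ restricts to zero on $f_i^{-1}(T)$. If $k$ is finite, it suffices for this that $a|_\gamma=0$ for the arcs over finite fields centered in $T$.
\end{prop}

\begin{proof}
Choose a smooth connected $S$, open in the support of $a$, on which $a$ is a virtual isocrystal. Apply Lemma \ref{alter} and put $e=(f^*a|_V)^\natural$. For a small enough dense open $S'\subset S$ we have $a\cdot\one_{S'}=f_*(e\cdot\one_{f^{-1}S'})$. We repeat this on the complement of $S'$ and conclude by noetherian induction.

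By \ref{arcs} and \eqref{arcvalue}, every value $e_i(y)$ equals $a|_\gamma$ for an arc $\gamma$ with center $f_i(y)$, defined over the same field as $y$. The last two assertions follow from Proposition \ref{inj}, applied to $f_i^{-1}(T)$.
\end{proof}

\begin{thm}[Locality]\label{locality}
Let $X$ be a proper space, $j\colon U\to X$ an open immersion with complement $i\colon Z\to X$, and $b\in K_0(U)$.

{\normalfont(i)} There is a unique class $\Psi(b)\in K_0(Z)$ such that $i^*j_*b=(1-\LL)\Psi(b)$. The operation $\Psi$ commutes with proper push-forward and with smooth pull-back.

{\normalfont(ii)} If $e\in K_0(X)$ is virtually smooth, then $j_*(j^*e\cdot b)=e\cdot j_*b$. Hence $\Psi(j^*e\cdot b)=i^*e\cdot\Psi(b)$.

{\normalfont(iii)} If $a\in K_0(X)$ is null along a closed $T\subset Z$, then $\Psi(j^*a)$ restricts to zero on $T$.
\end{thm}

\begin{proof}
Choose a smooth connected $S\subset U$, open in the support of $b$, on which $b$ and $e$ are virtual isocrystals. Apply Lemma \ref{alter} to their constituents. Let $g\colon V\to U$ be induced by $f$, and put $c=g^*b$. The class $g_*c$ is supported on the closure of $S$ and agrees with $b$ on a dense open subspace of $S$. By noetherian induction, it suffices to prove (ii), and the existence in (i), for $b=g_*c$. In that case $j_*b=f_*J_*c$.

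The preimage of $Z$ lies in the boundary of $\mc{Y}$. There $J_*c$ is divisible by $1-\LL$, by Proposition \ref{core}. This gives the existence of $\Psi(b)$. Uniqueness follows from Proposition \ref{inj}. The compatibilities then follow from those of $i^*j_*$, after cancelling $1-\LL$.

For (ii), let $y$ be a point of $D^{(r)}$, and choose an arc $\gamma$ centered at $y$ with generic point in $V$. By Proposition \ref{core} and \eqref{arcvalue},
\[
 J_*(g^*e\cdot c)(y)=(1-\LL)^r\,(f^*e)|_\gamma\cdot c|_\gamma=e(f(y))\cdot(J_*c)(y).
\]
Thus $J_*(g^*e\cdot c)=f^*e\cdot J_*c$, by Proposition \ref{inj}. Applying $f_*$, we get $j_*g_*(g^*e\cdot c)=e\cdot j_*b$. Restricting this equality to $U$ gives $g_*(g^*e\cdot c)=j^*e\cdot b$, and (ii) follows.

For (iii), decompose $a$ as in Proposition \ref{structure}. By (i) and (ii), $\Psi(j^*a)$ is a sum of direct images of multiples of the $e_i$. These vanish over $T$, and we conclude by proper base change.
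\end{proof}

On a curve, this $\Psi$ agrees with that of \ref{local}, by Lemma \ref{pairing}(i). We usually omit $j^*$ from the notation.

\section{The projective line}

In this section we prove the product formula on $\PP$, with coordinate $z$. We write the local terms in a form that will make sense on any space over $\PP$.

\subsection{Local terms}

\subsubsection{}\label{kernel}
Let $s$ be a closed point of $\PP$, and $\tilde s$ the tautological rational point of $\PP\otimes k_s$. Put $u_s=z-\tilde s$ if $s\ne\infty$, and $u_\infty=1/z$. Let $L$ be a finite Galois extension of $k_s(\!(u_s)\!)$, with $G$, $l$ and $C_L$ as in \ref{local}. If $s=\infty$, the cover $C_L$ is tame at $z=0$. In this case, let $C_L^0$ be the Katz--Gabber extension of its restriction to $\eta_0$. Define
\[
 H_{s,L}:=\begin{cases}[R\Gamma_c(C_L,\ms{L}(u_s))]&\text{if }s\neq\infty,\\[2pt]
 [R\Gamma_c(C_L,\one)]-[R\Gamma_c(C_L^0,\ms{L}(z))]&\text{if }s=\infty.\end{cases}
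\]
This is a virtual $F$-isocrystal over $l$ with semilinear $G$-action. We use the same symbol for the virtual module on $\eta_s$ that it defines, and for its canonical extension, extended by zero to $\PP\otimes k_s$.

If $L\subset L'$, the covers attached to $L$ are the quotients by $\mathrm{Gal}(L'/L)$ of those attached to $L'$. Therefore
\begin{equation}\label{compatible}
 \text{no constituent of $H_{s,L'}-H_{s,L}$ has invariants under the inertia group of $L'/L$.}
\end{equation}

For $a\in K_0(\PP)$, choose $L$ splitting the constituents of $a|_{\eta_s}$, and put
\[
 \alpha_s(a):=a(s)+\Psi(a|_{\eta_s}\cdot H_{s,L})\in K_0(k_s).
\]
By \eqref{compatible}, this does not depend on $L$.

\subsubsection{}\label{explicit}
We can make $\alpha_s$ explicit. For $s\ne\infty$, let $a_s$ be the class on the affine line over $k_s$, with coordinate $u_s$, which equals $a(s)$ at the origin and $(a|_{\eta_s})^{\can}$ on $\Gm$. If $V$ is split by $L$, then $R\Gamma_c(\Gm,V^{\can}\otimes\ms{L})=(V_0\otimes R\Gamma_c(C_L,\ms{L}))^G$. Hence
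\begin{equation}\label{finite}
 \alpha_s(a)=R\Gamma_c\bigl(\Aa\otimes k_s,\ a_s\cdot\ms{L}(u_s)\bigr)\qquad(s\ne\infty).
\end{equation}
This vanishes if the germ of $a$ at $s$ is constant, that is, if $a|_{\eta_s}=a(s)$. So it vanishes for almost all $s$.

Next, let $V$ be a simple module on $\eta_\infty$, and let $a$ be the extension by zero of $V^{\can}$. The same computation gives
\begin{equation}\label{infinite}
 \alpha_\infty(a)=R\Gamma(\PP,a)-\alpha_0(a).
\end{equation}

By the Grothendieck--Ogg--Shafarevich formula, for any $a$ and with $V=a|_{\eta_s}$,
\begin{equation}\label{ranks}
 \rk\alpha_s(a)=\begin{cases}\rk a(s)-\irr V-\rk V&\text{if }s\ne\infty,\\ \rk a(s)-\irr V+\rk V&\text{if }s=\infty.\end{cases}
\end{equation}

\subsection{Stationary phase in the Grothendieck group}

\subsubsection{}\label{fourier}
Let $w$ be the dual coordinate. Extend $\ms{L}(zw)$ by zero to $\PP\times\PP$, and put $\ms{F}(a):=p_{2*}(p_1^*a\cdot\ms{L}(zw))$. Up to a shift, a twist and the sign of $w$, this is the Fourier transform of Noot-Huyghe. We use two facts, both valid over a perfect field.
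\begin{enumerate}
 \item[(F1)] For any complex $N$ on the affine $w$-line, the extension by zero of $\ms{L}(zw)\otimes p_2^*N$ across $\Aa\times\{\infty\}$ equals its direct image. This is Huyghe's theorem that the transforms with and without supports agree, cf.\ \cite[3.2.2]{AM}.
 \item[(F2)] Suppose a holonomic module on $\Aa$ is singular only at $0$ and regular at infinity. Then its transform is an isocrystal on $\Gm$, regular at $0$, with differential slopes $<1$ at infinity \cite[4.1.7]{AM}. The determinant of the transform is then regular at both points, because in rank one the slope is an integer.
\end{enumerate}

Let $W$ be an isocrystal on $\Gm$, in the variable $w$. For $a\in K_0(\PP)$, put
\[
 \Theta(a):=\Psi\bigl(p_1^*a\cdot\ms{L}(zw)\cdot p_2^*W\bigr)\in K_0(\PP\times\{\infty\}).
\]

\begin{lem}\label{theta}
If $a$ has a constant germ at every point of $\Aa$ and is regular at infinity, then $\Theta(a)=0$.
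\end{lem}

\begin{proof}
By (F1), $\Theta(a)$ vanishes on every open subset of $\Aa$ where $a$ is a virtual isocrystal. Let $s$ be one of the other points of $\Aa$. After extending $k$ to $k_s$, the class $a-a(s)$ is null at $\tilde s$. By Theorem \ref{locality}(iii), $\Theta(a)(s)=a(s)\cdot\Theta(\one)(s)=0$.

It remains to treat $z=\infty$. By Theorem \ref{locality}(iii), we may replace $a$ by the extension by zero of $V^{\can}$, with $V$ a simple regular module on $\eta_\infty$. We show that the stalk at $(\infty,\infty)$ of the direct image across $w=\infty$ vanishes as a complex. For this we may extend $k$ and forget Frobenius. So we may assume that $V^{\can}$ is a Kummer isocrystal $\ms{K}$.

Put $M=\ms{K}(z)\otimes\ms{L}(zw)\otimes W(w)$ on $\Gm^2$. By (F1), with the variables exchanged, the stalk in question is that of the direct image of $M$ on $\PP\times\PP$. In the coordinates $v=zw$ and $w$,
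\[
 M=(\ms{K}\otimes\ms{L})(v)\boxtimes(\ms{K}^{-1}\otimes W)(w).
\]
The first factor has rank one and is irregular at infinity. By the K\"unneth formula, the direct image of $M$ has zero stalk at $v=w=\infty$.

Blow up this point. The exceptional curve is the $z$-line. The chart with coordinates $(1/z,1/w)$ is also a chart of the original $\PP\times\PP$. By proper base change, the direct image of $M$, restricted to the exceptional curve, has no cohomology. By (F1), it is concentrated at $z=0$ and $z=\infty$. So both stalks vanish.
\end{proof}

\begin{thm}\label{line}
For every $a\in K_0(\PP)$ we have $R\Gamma(\PP,a)\equiv\sum_s r_{s*}\alpha_s(a)$.
\end{thm}

\begin{proof}
The formula is clear for punctual classes. By \eqref{infinite}, it holds for canonical extensions from infinity. Subtracting such classes, we may assume that $a$ is null at $\infty$. Then $\alpha_\infty(a)=0$. Let $S\subset\Aa$ be the finite set of points where the germ of $a$ is not constant.

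\emph{Step 1: $\ms{F}(a)$ has a constant germ at each point $w_0$ of $\Aa$.} We may assume $w_0$ rational. Let $W$ be the canonical extension of a simple module on $\eta_{w_0}$. Consider the class $\Psi(p_1^*a\cdot\ms{L}(zw)\cdot p_2^*W)$ on $\PP\times\{w_0\}$. On $\Aa$ it equals $a\cdot\ms{L}(zw_0)\cdot\Psi(W)$, by the K\"unneth formula. At infinity it vanishes, by Theorem \ref{locality}(iii). Pushing forward gives $\Psi(\ms{F}(a)\cdot W)=\ms{F}(a)(w_0)\cdot\Psi(W)$. We conclude by Lemma \ref{pairing}(ii).

It follows that the generic rank of $\ms{F}(a)$ is $\chi(\PP,a)$. By \ref{rankone}, its generic determinant extends to an isocrystal $Q$ on $\Aa$, with $Q(0)=\det R\Gamma(\PP,a)$.

\emph{Step 2: stationary phase.} View $a_s$ as a class in the variable $z=u_s+\tilde s$. Then $d=a-\sum_{s\in S}r_{s*}a_s$ satisfies the hypotheses of Lemma \ref{theta}. So $\Psi(\ms{F}(d)|_{\eta_\infty}\cdot W)=R\Gamma(\PP,\Theta(d))=0$ for every $W$. By Lemma \ref{pairing}(ii), $\ms{F}(d)|_{\eta_\infty}=0$. In other words,
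\begin{equation}\label{SP}
 \ms{F}(a)|_{\eta_\infty}=\sum_{s\in S}r_{s*}\bigl(\ms{L}(\tilde sw)\cdot B_s\bigr)\big|_{\eta_\infty},
\end{equation}
where $B_s$ is the Fourier transform of $a_s$ in the variable $u_s$. By (F2), $B_s$ is a virtual isocrystal on $\Gm$. By \eqref{finite}, $B_s(1)=\alpha_s(a)$. Taking ranks in \eqref{SP} gives the equality of ranks in the theorem.

\emph{Step 3: determinants.} Put
\[
 P=\bigotimes_{s\in S}N_s(\ms{L}(\tilde sw))^{\rk B_s},\qquad T=\bigotimes_{s\in S}\det r_{s*}B_s.
\]
The isocrystal $P$ is defined on $\Aa$, and $P(0)$ is trivial. The isocrystal $T$ is defined on $\Gm$, and it is regular at $0$ and $\infty$ by (F2). By \eqref{SP}, $Q\otimes P^{-1}$ and $T$ have isomorphic modules on $\eta_\infty$.

So $Q\otimes P^{-1}$ is regular at infinity. By \ref{rankone} it is constant, with value $Q(0)$. Then $T$ extends across $\infty$ with value $Q(0)$. Being regular at $0$, it is also constant. Therefore
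\[
 \det R\Gamma(\PP,a)=Q(0)=T(1)=\prod_{s\in S}\det r_{s*}\alpha_s(a).\qedhere
\]
\end{proof}

\section{Local epsilon factors and the product formula}

We construct the local factors in \S\ref{s:factors} and state the main results in \S\ref{s:statement}. They are proved in \S\ref{s:proof} and \S\ref{s:curves}. The twist formulas are in \S\ref{s:twist}.

\subsection{Local factors in any dimension}\label{s:factors}

\subsubsection{}\label{relative}
Let $X$ be a proper space, $t\colon X\to\PP$ a morphism, and $s\in|\PP|$. The fiber of $X\otimes k_s$ over $\tilde s$ is $X_s$. For $a\in K_0(X)$ and $L$ as in \ref{kernel}, consider
\begin{equation}\label{alphadef}
 \alpha_s(a):=a|_{X_s}+\Psi(a\cdot t^*H_{s,L})\in K_0(X_s),
\end{equation}
where $\Psi$ is taken along this fiber in $X\otimes k_s$.

\begin{lem}\label{stable}
The class \eqref{alphadef} is independent of $L$ for $L$ large enough.
\end{lem}

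\begin{proof}
We may assume that $a$ is the class of a holonomic module $\ms{M}$. By \eqref{compatible}, it suffices to find $L$ with the following property. Whenever $W$ is split by some $L'\supset L$ and has no invariants under the inertia group of $L'/L$, the complex $i^*j_*(\ms{M}\otimes t^*W^{\can})$ vanishes. To check this we may pass to an \'etale atlas, forget Frobenius, and work over the strict henselization $S$ of $\PP$ at $s$.

Abe's finiteness theorem \cite[Theorem 2.2]{Ab2} states that $\varinjlim_{S'}\Psi^{\mathrm{un}}(\ms{M}|_{X\times S'})$ is holonomic. Here $S'$ runs over the normalizations of $S$ in finite separable extensions, and $\Psi^{\mathrm{un}}$ is the unipotent nearby cycle functor of \cite{AC2}. The transition maps are split injections. So they are isomorphisms from some $L$ on.

Let $R_L$ be the direct image of $\one$ under the cover of the punctured trait given by $L$. Then $\Psi^{\mathrm{un}}(\ms{M}\otimes t^*(R_{L'}/R_L))=0$ for all $L'\supset L$. Any $W^{\can}$ as above is a direct summand of a sum of copies of $R_{L'}/R_L$. Finally, $i^*j_*$ is, up to a shift, the cone of the monodromy operator on $\Psi^{\mathrm{un}}$.
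\end{proof}

From now on $L$ is taken large enough. For $X=\PP$ and $t=\mathrm{id}$ we recover \ref{kernel}.

\begin{prop}\label{operator}
We have $\alpha_s(a)=0$ for almost all $s$. Let $A_t(a)\in K_0(X)$ be the sum of the direct images of the $\alpha_s(a)$. Then:

{\normalfont(i)} $A_t\circ f_*=f_*\circ A_{t\circ f}$ for every morphism $f\colon X'\to X$ of proper spaces;

{\normalfont(ii)} $A_t(e\cdot a)=e\cdot A_t(a)$ if $e$ is virtually smooth;

{\normalfont(iii)} $R\Gamma(X,A_t(a))\equiv R\Gamma(X,a)$.
\end{prop}

\begin{proof}
For each $\alpha_s$, properties (i) and (ii) follow from Theorem \ref{locality} and the projection formula.

We prove the finiteness by induction on the dimension of the support of $a$. Apply Proposition \ref{structure}. Modulo classes with support of smaller dimension, $a$ is a sum of classes $f_*e$, with $e$ virtually smooth on $\mc{Y}=[Y/G]$ and $Y$ integral. If $Y$ maps to a closed point of $\PP$, there is nothing to prove.

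Otherwise, apply de Jong's equivariant theorem to the generic fiber of $Y\to\PP$ over the perfect closure of $k(z)$, as in Lemma \ref{alter}. Descend the result to some $k(z^{1/p^m})$ and choose an equivariant projective model. Replacing $\mc{Y}$ by this model changes $f_*e$ by a class with support of smaller dimension. So we may assume that $Y\to\PP$ factors through a purely inseparable cover $P'\to\PP$ and is smooth over a dense open subset of $P'$.

Let $s\ne\infty$ lie below this open subset. By smooth base change, $\alpha_s(\one_{\mc{Y}})$ is the pull-back of $\alpha_s(\one_{\PP})$, which is zero. Hence $\alpha_s(f_*e)=f_*(e\cdot\alpha_s(\one_{\mc{Y}}))=0$.

Finally, (i) gives $R\Gamma(X,A_t(a))=\sum_s r_{s*}\alpha_s(t_*a)$. So (iii) is Theorem \ref{line} for $t_*a$.
\end{proof}

\begin{dfn}\label{frame}
A \emph{frame} $\bt$ of a proper $k$-scheme $X$ consists of a morphism $\rho\colon X'\to X$, an open subscheme $U\subset X'$, and a finite morphism $(t_1,\dots,t_n)\colon X'\to(\PP)^n$. We require that $\rho$ identify $U$ with the disjoint union of the strata of a stratification of $X$.
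\end{dfn}

A finite morphism $X\to(\PP)^n$ gives a frame, with $X'=U=X$. Frames exist in general. Let $Z$ be an irreducible component of $X_{\mathrm{red}}$. Take a finite affine open cover of $Z$, and let $t_1,\dots,t_n\in k(Z)$ include generators of each coordinate ring. The closure $Z'$ of their graph in $Z\times(\PP)^n$ is birational to $Z$. It injects into $(\PP)^n$: where the generators belonging to one chart are finite, they determine the image in $Z$. So $Z'$ is finite over $(\PP)^n$. Continue by noetherian induction, take the disjoint union, and add constant functions to make $n$ uniform.

\begin{dfn}\label{factors}
Let $\bt$ be a frame of $X$ and $a\in K_0(X)$. Put
\[
 A_{\bt}(a):=\rho_*A_{t_n}\cdots A_{t_1}(\one_U\cdot\rho^*a)\in K_0(X).
\]
For $x\in|X|$, let $A_x(a,\bt)\in K_0(k_x)$ be its value at $x$. The \emph{local epsilon factor} and the \emph{local multiplicity} of $a$ at $x$ are
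\[
 \varepsilon_x(a,\bt):=\det\bigl(r_{x*}A_x(a,\bt)\bigr)^{-1}\in\Pic(k),\qquad m_x(a,\bt):=\rk A_x(a,\bt).
\]
\end{dfn}

Both are homomorphisms in $a$.

\subsection{Statement of the main results}\label{s:statement}

\begin{thm}[Product formula]\label{main}
Let $X$ be a proper scheme over a perfect field $k$ of characteristic $p$, and let $\bt$ be a frame of $X$. Let $a\in K_0(X)$ be the class of a bounded holonomic $F$-complex.

{\normalfont(i)} We have $A_x(a,\bt)=0$ for almost all $x\in|X|$, and
\begin{equation}\tag{PF}
 \varepsilon(X,a)=\prod_{x\in|X|}\varepsilon_x(a,\bt),\qquad \chi(X,a)=\sum_{x\in|X|}\deg(x)\,m_x(a,\bt).
\end{equation}

{\normalfont(ii)} Let $a'\in K_0(X)$. If $a|_\gamma=a'|_\gamma$ for every arc $\gamma$ centered at $x$, then $A_x(a,\bt)=A_x(a',\bt)$. In particular, $a$ and $a'$ have the same local factor at $x$. If $k$ is finite, arcs over finite fields suffice.

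{\normalfont(iii)} If $e\in K_0(X)$ is virtually smooth, then $A_x(ea,\bt)=e(x)A_x(a,\bt)$. Hence
\[
 \varepsilon_x(ea,\bt)=\varepsilon_x(a,\bt)^{\rk e(x)}\cdot N_x(\det e(x))^{-m_x(a,\bt)}.
\]
\end{thm}

\begin{rem}
On a smooth curve, (ii) says that the factor at $x$ depends only on the germ $a|_{S_x}$, which is the locality property of \cite{AM}. In general, let $E$ be an isocrystal on an open subset $V\subset X$, extended by zero. Its restrictions to arcs centered at $x$ are pulled back from the intersection of the tube $]x[$ with a strict neighborhood of $]V[$. So the factor at $x$ depends only on the restriction of $E$ to this intersection.
\end{rem}

For curves, the frame can be replaced by a differential form. Let $a$ be a class of generic rank $r$ on a smooth curve. Its conductor at $x$ is $n_x(a):=r+\irr(a|_{\eta_x})-\rk a(x)$.

\begin{thm}\label{curves}
To a germ $a|_{S_x}$ and a non-zero form $\omega_x$ on $\eta_x$ one can attach an element $\varepsilon(a|_{S_x},\omega_x)\in\Pic(k_x)$, multiplicative in $a$, with the following properties.

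{\normalfont(i)} Let $X$ be a smooth proper connected curve over a perfect field $k$, with $C$ geometric components of genus $g$. Let $a\in K_0(X)$ have generic rank $r$, and let $\omega\ne0$ be a meromorphic form on $X$. Then
\[
 \varepsilon(X,a)=\LL^{C(1-g)r}\prod_{x\in|X|}\delta_x^{n_x(a)}\,N_x\,\varepsilon(a|_{S_x},\omega_x).
\]

{\normalfont(ii)} Suppose $k$ is finite. Then $(-1)^{n_x(a)}$ times the Frobenius eigenvalue of $\varepsilon(a|_{S_x},\omega_x)$ is the local factor of {\normalfont\cite[\S7.1]{AM}}, and {\normalfont(i)} is the product formula {\normalfont\cite[Theorem 7.2.5]{AM}}.
\end{thm}

\subsection{Proof of the product formula}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $b=\one_U\cdot\rho^*a$, so that $\rho_*b=a$. Put $A=A_{t_n}\cdots A_{t_1}$. We use the same letter for the corresponding operator on any proper space over $X'$.

(i) Each $A_{t_i}$ produces a class supported on finitely many fibers of $t_i$. It does not enlarge supports, by Proposition \ref{operator}(i). So $A(b)$ is supported on finitely many fibers of $(t_1,\dots,t_n)$, that is, on a finite set. Applying Proposition \ref{operator}(iii) $n$ times, we get
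\[
 R\Gamma(X,a)=R\Gamma(X',b)\equiv R\Gamma(X',A(b))=\sum_{x\in|X|}r_{x*}A_x(a,\bt).
\]
Taking determinants and ranks gives (PF).

(ii) By additivity we may assume that $a'=0$. Then $b$ is null along $\rho^{-1}(x)$. By Proposition \ref{structure}, $b=\sum f_{i*}(e_i\cdot\one_{V_i})$, with each $e_i$ virtually smooth and zero on the fiber over $x$. For finite $k$, that proposition needs only arcs over finite fields. By Proposition \ref{operator}(i) and (ii),
\[
 A_{\bt}(a)=\sum_i(\rho f_i)_*\bigl(e_i\cdot A(\one_{V_i})\bigr).
\]
This vanishes at $x$, by proper base change.

(iii) Proposition \ref{operator}(ii) and the projection formula give $A_{\bt}(ea)=eA_{\bt}(a)$. The formula for $\varepsilon_x$ follows from \eqref{detrules}.
\end{proof}

\subsection{Proof for curves and differential forms}\label{s:curves}

\subsubsection{}\label{symbol}
We recall the local symbol. Let $\mc{K}=\kappa(\!(u)\!)$, with $\kappa$ finite over $k$ and valuation $v$. A module $P$ of rank one on $\eta$ is the product of a constant module $P_0$ and the module of a character $\chi$ of $\mathrm{Gal}(\mc{K}^{\mathrm{sep}}/\mc{K})$ which is finite on inertia. For $g\in\mc{K}^*$, put
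\[
 \langle P,g\rangle:=P_0^{v(g)}\cdot\partial(\chi,g)\in\Pic(\kappa).
\]
Here $\partial(\chi,g)$ is the $\mc{O}_\Lambda^*$-valued character of $\mathrm{Gal}(\overline\kappa/\kappa)$ defined as follows. For every continuous $\lambda\colon\mc{O}_\Lambda^*\to\mathbb{Q}/\mathbb{Z}$, the character $\lambda\circ\partial(\chi,g)$ is the residue of the cyclic algebra $(\lambda\chi,g)\in\mathrm{Br}(\mc{K})$. We normalize residues so that $\partial(\chi,g)=\chi^{v(g)}$ for unramified $\chi$.

The symbol is bimultiplicative. It is trivial for $g$ close to $1$, because such a $g$ is the norm of a unit from a field over which $\chi$ is unramified. For finite $\kappa$ it is the symbol of local class field theory. For an isocrystal $P$ of rank one on an open subset of a proper smooth curve and a rational function $g\ne0$, Faddeev's reciprocity law \cite[\S6.4]{GS} gives
\begin{equation}\label{recip}
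 \prod_xN_x\langle P|_{\eta_x},g\rangle=1.
\end{equation}

\subsubsection{}\label{formal}
Let $t\in\mc{K}$ with $dt\neq0$, and let $s\in\PP(\kappa)$ be its value at the closed point. Then $\mc{K}$ is finite and separable over $\kappa(\!(u_s)\!)$. For a germ $(a_0,V)\in K_0(\kappa)\times K_0(\eta)$ with $\rk V=0$, put
\[
 e(a_0,V;t):=\det\bigl(a_0+\Psi(V\cdot t^*H_{s,L})\bigr)^{-1}\in\Pic(\kappa),
\]
with $L$ large. The classes $H_{s,L}$ are compatible with finite extensions of the ground field. So for a finite separable $T\colon X\to\PP$ and a class $a$ of generic rank zero on the curve $X$, we have $e(a|_{S_x};T)=\det A_x(a,T)^{-1}$.

Apply \eqref{ranks} to the direct image of a germ, and use the conductor formula for induced representations. We find
\[
 m_x(a,T)=-n_x(a),\qquad m_x(\one,T)=-v_x(dT).
\]
So Theorem \ref{main} reads
\begin{equation}\label{PFT}
 \varepsilon(X,a)=\prod_x\delta_x^{n_x(a)}N_x\,e(a|_{S_x};T).
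\end{equation}
Moreover, $e(a|_{S_x};T)=(\det a(x))^{v_x(dT)}$ wherever the germ of $a$ is constant.

\begin{lem}\label{change}
For $t,t'\in\mc{K}$ with non-zero differentials,
\[
 e(a_0,V;t')=e(a_0,V;t)\cdot\langle\det V,dt'/dt\rangle.
\]
\end{lem}

\begin{proof}
We may assume that $k=\kappa$ and $a_0=0$. We first show that $e(0,V;t)$ is locally constant in $t$. If $t_1$ is close to $t$, Hensel's lemma gives an automorphism $\theta$ of $\mc{K}$, close to the identity, with $\theta(t)=t_1$. Let $L$ split $V$. By Krasner's lemma, $\theta$ has a unique lifting to $L$ close to the identity. This lifting commutes with $\mathrm{Gal}(L/\mc{K})$ and is trivial on the residue field. So $\theta$ fixes $V$, and $e(0,V;t_1)=e(0,V;t)$.

Now let $a$ be the extension by zero of $V^{\can}$ to the projective $u$-line. Choose rational functions $T$ and $T'$ which are close to $t$ and $t'$ at $0$, and both close to $u$ at $\infty$. Put $g=dT'/dT$. Compare \eqref{PFT} for $T$ and for $T'$. The factors at infinity agree, and we get
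\[
 \frac{e(0,V;t')}{e(0,V;t)}=\prod_{x\in|\Gm|}N_x(\det a(x))^{-v_x(g)}.
\]
Since $g$ is close to $1$ at infinity, \eqref{recip} shows that the right side is $\langle\det V,g\rangle$. This equals $\langle\det V,dt'/dt\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $a$ have generic rank $r$. Choose any $t$ with $dt\ne0$, and define
\[
 \varepsilon(a|_{S_x},\omega_x):=e\bigl((a-r\one)|_{S_x};t\bigr)\cdot\langle\det a|_{\eta_x},\,\omega_x/dt\rangle\cdot\LL^{r\,v_x(\omega)}.
\]
By Lemma \ref{change}, this does not depend on $t$.

If $r=0$, then (i) follows from \eqref{PFT} and \eqref{recip}. If $a=\one$, the left side of (i) is $\LL^{C(g-1)}$, since the pairing on $H^1$ is alternating. The right side is $\LL^{C(1-g)}\LL^{C(2g-2)}$. This proves (i).

Now let $k$ be finite. The identification in (ii) is immediate for punctual germs. Under $\omega\mapsto g\omega$, both sides are multiplied by the Frobenius eigenvalue of $\langle\det a|_{\eta_x},g\rangle\LL^{r\,v_x(g)}$. So it suffices to treat a germ $(0,V)$ and $\omega=du$. Since $\alpha_0(\one)=0$, formula \eqref{finite} shows that our constant is
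\[
 \det\bigl(-F;R\Gamma_c(\Gm,V^{\can}\otimes\ms{L})\bigr)^{-1}.
\]
After extending scalars, we may assume that $V$ is a constant twist of a representation with finite image. This number is then read off from an Artin $L$-function. It equals the Deligne--Langlands constant $\varepsilon_0(V,du)$ by Laumon's determinant formula \cite[3.5.1.1]{Lau}, in the form given in \cite[\S1]{Gu1}; see also \cite[7.5.4]{AM}.

Finally, the Frobenius eigenvalue of $\delta_x$ is $(-1)^{\deg(x)-1}$, and $\sum\deg(x)n_x(a)$ has the parity of $\chi(X,a)$. So taking Frobenius eigenvalues in (i) gives \cite[Theorem 7.2.5]{AM}.
\end{proof}

\subsection{Twist formulas}\label{s:twist}

Let $P$ be a convergent $F$-isocrystal of rank one on a proper scheme $X$. For a zero-cycle $\xi=\sum n_x[x]$, put $P(\xi):=\prod N_x(P(x))^{n_x}\in\Pic(k)$. By \eqref{recip}, this depends only on the class of $\xi$ in $CH_0(X)$. Given a frame, put
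\[
 c_{\bt}(a):=\sum_xm_x(a,\bt)[x].
\]
This cycle has degree $\chi(X,a)$.

\begin{cor}\label{twist}
Consider one of the following situations.

{\normalfont(a)} $V=X$ is proper and connected, and $E=\oE$ is a convergent $F$-isocrystal on $X$.

{\normalfont(b)} $X$ is smooth, projective and connected, $V$ is the complement of a strict normal crossing divisor $D$, and $E$ is a unipotent isocrystal on $V$, with logarithmic extension $\oE$.

Then for every $a\in K_0(V)$, extended by zero to $X$, and every frame $\bt$ of $X$,
\[
 \varepsilon(V,a\cdot E)=\varepsilon(V,a)^{\rk E}\cdot(\det\oE)(-c_{\bt}(a)).
\]
In particular, if $\mu$ denotes the slope of the determinant, then
\[
 \mu\bigl(R\Gamma_c(V,a\cdot E)\bigr)=\rk E\cdot\mu\bigl(R\Gamma_c(V,a)\bigr)+\chi(V,a)\cdot\mu(E).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{main}(i) and (iii), with $e=E$ in case (a) and $e=E^\natural$ in case (b). In case (b), $\det\oE$ has zero residues. So it is a convergent $F$-isocrystal on $X$, and its value at $x$ is $\det E^\natural(x)$.
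\end{proof}

For $a=\one$ the cycle can be replaced by a Chern class.

\begin{cor}\label{chern}
In situation {\normalfont(b)}, with $n=\dim X$,
\[
 \det R\Gamma_c(V,E)=\det R\Gamma_c(V,\one)^{\rk E}\cdot(\det\oE)\bigl(c_n(T_X(-\log D))\bigr).
\]
\end{cor}

\begin{proof}
By Corollary \ref{twist}, we may replace $E$ by $P=\det\oE$. Both $\one_V$ and $c_n(T_X(-\log D))$ are alternating sums of the corresponding classes of the smooth schemes $D_I$. So we may assume $D=\emptyset$. We must show that
\[
 \det R\Gamma(X,P-\one)=P(c_{\bt}(\one))\quad\text{equals}\quad P(c_n(T_X)).
\]
Both are multiplicative in $P$. They agree for constant $P$, since both cycles have degree $\chi(X,\one)$. So let $P$ correspond to a character $\chi\colon\pi_1(X)\to\mc{O}_\Lambda^*$.

By transfer, each of the two cycles defines a homomorphism $\mathrm{Gal}(\overline k/k)^{\mathrm{ab}}\to\pi_1(X)^{\mathrm{ab}}$. We must show that their composites with $\chi$ agree. This can be tested on the characters $\lambda\circ\chi$, with $\lambda$ of finite order. Such a character takes values in a field $W(\FF)[1/p](\zeta_{p^m})$. The cycle $c_{\bt}(\one)$ is the same for all coefficient fields with residue field $\FF$, because our constructions commute with extension of coefficients. So we may assume that $\chi$ has finite order.

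Spread out $X$, the cyclic cover defined by $\chi$, and a representative of $c_n(T_X)$ over a smooth connected $\FF$-scheme $B$. Relative crystalline cohomology commutes with base change. So $\det R\Gamma(X,P-\one)$ and $P(c_n(T_X))$ are the values at a $k$-point of two convergent $F$-isocrystals of rank one on $B$. At every closed point of $B$ they agree, by S.~Saito's theorem \cite{Sa} (see also \cite{UYZ}), which is the same formula for the $L$-function of an unramified character over a finite field. By \ref{rankone} and the Chebotarev theorem, they are isomorphic.
\end{proof}

\end{document}
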